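\documentclass[12pt]{amsart}
\usepackage{amsfonts, amsmath, amssymb, amsthm}

\newcommand\AAA{\mathbb{A}}
\newcommand\FF{\mathbb{F}}
\newcommand\GG{\mathbb{G}}
\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cO{\mathcal{O}}
\newcommand\cS{\mathcal{S}}
\newcommand\cT{\mathcal{T}}
\newcommand\cY{\mathcal{Y}}
\newcommand\pf{\mathrm{pf}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Set-theoretic complete intersections]{Set-theoretic complete
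intersections in affine space in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that over an algebraically closed field of positive characteristic,
every local complete intersection of codimension $r \geq 3$ in affine space
is the zero set of $r$ polynomials. Over such fields, this answers a question
of Murthy in every dimension and in every codimension other than two.
The conclusion also holds inside any smooth affine variety, provided that
the cycle class is torsion.
\end{abstract}

\maketitle

\section{Introduction}

Cowsik and Nori \cite{cn} showed that every curve in $\AAA^n$ over a field
of characteristic $p>0$ is a set-theoretic complete intersection, that is,
the zero set of $n-1$ polynomials. In higher dimension there are local
obstructions: two planes in $\AAA^4$ meeting in a point cannot be defined by
two equations even near that point. In 1975, Murthy \cite[p.~206]{murthy}
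asked whether every \emph{local complete intersection} in $\AAA^n$, for
instance every smooth subvariety, is a set-theoretic complete intersection.

The answer is yes for curves over any field, by Ferrand \cite{ferrand} and
Mohan Kumar \cite{mk}. For surfaces it is known under further hypotheses.
In particular it is known over $\overline{\FF}_p$, by Bloch, Murthy and
Szpiro \cite{bms} for $n=4$ and by Das \cite{das} for all $n$; see also
\cite{lyu, mz}. In arbitrary dimension, Boraty\'nski settled the case of a
trivial normal bundle \cite{bor1}, and reduced the question for a smooth
variety to the same question for the zero section of its normal bundle
\cite{bor2}.

Our result restricts neither the dimension nor the normal bundle.

\begin{theorem} \label{thm:main}
Let $k$ be a field containing $\overline{\FF}_p$, let $Y$ be a smooth affine
variety over $k$, and let $X \subset Y$ be a closed subscheme which is a local
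complete intersection of pure codimension $r \geq 3$. If the class of $X$ in
$\CH^r(Y)$ is torsion, then $X$ is the zero set of $r$ regular functions
on $Y$.
\end{theorem}

Since $\CH^r(\AAA^n) = 0$, we obtain the following.

\begin{cor} \label{cor:main}
Over an algebraically closed field of characteristic $p>0$, every local
complete intersection of pure codimension at least $3$ in $\AAA^n$ is a
set-theoretic complete intersection.
\end{cor}

Codimension one is trivial; codimension two is not covered by our argument.
Over an arbitrary field of characteristic $p$, the corollary
supplies equations with coefficients in a finite extension.

\section{Proof of the Theorem}

Fix $r \geq 3$ and put $\FF = \overline{\FF}_p$. Write $R^{\pf}$ for the
perfect closure of an $\FF_p$-algebra $R$. For a vector or matrix $g$ and a
power $q$ of $p$, write $g^{(q)}$ for the entrywise $q$-th power.

Let $B$ be a perfect ring and let $m \geq 2$. A \emph{move} on a tuple
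$f \in B^m$ adds to one entry an element of the radical of the ideal generated
by the other entries. We write $f \sim f'$, and call $f$ and $f'$
\emph{equivalent}, if they are joined by a sequence of moves. A \emph{monomial
map} is a tuple $(u_1x_1^{a_1}, \dots, u_mx_m^{a_m})$ with the $u_i$ units and
the $a_i \in \ZZ[1/p]$ positive; it is a \emph{power map} if all $u_i = 1$.
The radical of an ideal of $B$ is generated by the $p$-power roots of its
generators, so we have the following facts.
\begin{enumerate}
\item[(M1)] Equivalent tuples have the same zero set. Ring homomorphisms
preserve equivalence, and moves lift along surjections.
\item[(M2)] If $\mu$ is a monomial map and $f \sim f'$, then
$\mu(f) \sim \mu(f')$.
\item[(M3)] Let $B[\tau^{\pm1}]$ be the twisted Laurent ring with
$\tau b = b^p\tau$, acting on $B$ with $\tau$ as Frobenius. The equivalence
classes are the orbits of the elementary group $E_m(B[\tau^{\pm1}])$. By
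Whitehead's lemma this group contains $\diag(u^{p-1},1,\dots,1)$ for
$u \in B^\times$, because $u^{p-1} = \tau u\tau^{-1}u^{-1}$.
\end{enumerate}

A \emph{system} on a vector bundle $N$ of rank $m$ over a ring $R$ is an
$m$-tuple in $\cO(N)^{\pf}$ whose zero set is the zero section. A system over
$R[T_1,\dots,T_j]$, on a bundle extended from $R$, is \emph{steady} if it is
equivalent to a system over $R$. Our goal is the following statement.

\begin{prop} \label{prop:bundle}
Let $N$ be a vector bundle of rank $r \geq 3$ on a smooth affine
$\FF$-scheme $Y$. If $c_r(N) \in \CH^r(Y)$ is torsion, then there is a system
on $N$.
\end{prop}

Step~1 deduces the theorem from this. Steps~2 and~3 show that systems can be
patched up to homotopy, so that we face an obstruction problem. Its torsion
part is handled by the invariants of finite linear groups (Steps~4 and~6).
Frobenius removes its rational part (Steps~5 and~7), except for the class
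$c_r(N)$ (Step~8). The use of finite linear groups to approximate $\GL_m$
modulo primes goes back to Quillen's proof of the Adams conjecture
\cite{adams}.

\subsection*{Step 1: Reduction to vector bundles}

Assume Proposition~\ref{prop:bundle}. It then holds over $k$ as well, since
the variety, the bundle and a rational equivalence can all be spread out over
a smooth $\FF$-subalgebra of $k$. After raising its entries to a power of $p$,
a system consists of regular functions on $N$.

Let $I$ be the ideal of $X$. The projective module $I/I^2$ lifts to the
henselization of $Y$ along $X$. So there are an affine \'etale map $Y' \to Y$
with $X \times_Y Y' = X$, a bundle $N$ of rank $r$ on $Y'$, and a section $s$
of $N$ with zero scheme $X$. The class $c_r(N) = [X]$ is torsion, so there is a
system $f$ of regular functions on $N$. Its zero scheme is finite and flat
over $Y'$. By raising one entry to a suitable power on each component of $Y'$,
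we may assume that the degree is a constant $d$.

The functions $f \circ s$ define a thickening of $X$ in $Y'$, hence in $Y$,
with cycle $d[X]$. Its ideal $J \subset \cO(Y)$ has the form
$(a_1,\dots,a_r) + J^2$. In this situation a theorem of Boraty\'nski
(\cite{bor1}; see also \cite[Theorem~2.2]{murthy2}) says that
$(a_1,\dots,a_{r-1}) + J^{(r-1)!}$ is a quotient of a projective module of
rank $r$. Thus there is a bundle $N_1$ of rank $r$ on $Y$ with a section $s_1$
whose zero set is $X$, and $c_r(N_1) = (r-1)!\,d\,[X]$ is torsion. Composing
$s_1$ with a system on $N_1$ proves Theorem~\ref{thm:main}.

\subsection*{Step 2: Patching}

We work with Zariski sheaves of spaces on the category of smooth affine
$\FF$-schemes, or of such schemes with a map to $Y$. Simplicial presheaves are
sheafified when necessary. Fibers and pushouts of sheaves are homotopy fibers
and homotopy pushouts. Each scheme in the site has finite dimension, so
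Postnikov towers converge, and equivalences can be tested on the stalks at
local rings of smooth varieties. Call a sheaf $\cY$ \emph{semi-invariant} if
each map $\cY(R) \to \cY(R[T])$ is an equivalence onto a union of components.
The loop sheaves of such a sheaf are $\AAA^1$-invariant.

Let $R[\Delta^\bullet]$ be the usual simplicial polynomial ring. For $N$ of
rank $r$, let $\cS_N(R)$ be the simplicial set whose $j$-simplices are the
steady systems on $N$ over $R[\Delta^j]$. The next lemma adapts the patching
arguments of Quillen \cite{quillen} and Suslin \cite{suslin1}.

\begin{lemma} \label{lem:patch}
\begin{enumerate}
\item[(a)] For $R$ regular, a system over $R[T_1,\dots,T_j]$ which is steady
Zariski locally on $\Spec R$ is steady.
\item[(b)] $\cS_N$ is a presheaf of Kan complexes satisfying Zariski descent.
\item[(c)] $\cS_N$ is semi-invariant.
\end{enumerate}
\end{lemma}
\begin{proof}
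We may assume that $R$ is a domain. Put
$E(R) = E_r(\cO(N_R)^{\pf}[\tau^{\pm1}])$. We first show that for
$0 \neq s \in R$,
\begin{equation} \label{eq:dilate}
\gamma(U) \in E(R_s[U]),\ \gamma(0) = 1 \quad \Longrightarrow \quad
\gamma(s^jU) \in E(R[U]) \text{ for } j \gg 0.
\end{equation}
Call a sequence $(a_j)$ of twisted Laurent polynomials \emph{small} if it
involves only finitely many powers of $\tau$ and, for each $i$, the
coefficients of $a_j$ lie in $s^i\cO(N_{R[U]})^{\pf}$ for $j \gg 0$.
Multiplication on either side by a fixed element defined over $R_s$ preserves
smallness, and each small sequence is a product of two small sequences.

The sequence $\gamma(s^jU)$ is a product of conjugates, by fixed elements of
$E(R_s)$, of elementary matrices with small entries. By the Steinberg
relations, the conjugate of such an elementary matrix by a fixed elementary
matrix is a product of elementary matrices with small entries. (If the two are
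in opposite positions, first write the small one as a commutator, using a
third index.) This proves \eqref{eq:dilate}.

(a) Suppose $f(T) = \gamma(T)f(0)$ over $R_s$. Applying \eqref{eq:dilate} to
$\gamma((V+U)T)\gamma(VT)^{-1}$ gives $f((V+s^jU)T) \sim f(VT)$ over
$R[T,U,V]$. The elements $a \in R$ with $f((V+aU)T) \sim f(VT)$ form an ideal.
By hypothesis this is the unit ideal, so $f(T) \sim f(0)$.

(b) Each component of $\cS_N(R)$ is a homogeneous space under the simplicial
group $E(R[\Delta^\bullet])$, so it is a Kan complex. By
\cite[\S2.1 and Theorem~3.2.5]{ahw1}, it suffices to check descent for a cover
by $R_s$ and $R_t$ with $sR+tR = R$.

Every element of $E(R_{st})$ has the form $\gamma(1)$ with
$\gamma \in E(R_{st}[U])$ and $\gamma(0)=1$. Write $as^j + bt^j = 1$ with $j$
large. Then \eqref{eq:dilate} shows that
\[
\gamma(1) = \bigl(\gamma(as^j+bt^j)\gamma(as^j)^{-1}\bigr)\gamma(as^j)
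\in E(R_s)E(R_t).
\]
Write $\cS_s$ and $E_s$ for $\cS_N(R_s)$ and $E(R_s[\Delta^\bullet])$, and
similarly for $t$ and $st$. Let $P$ consist of the triples
$(f_1,f_2,g) \in \cS_s \times \cS_t \times E_{st}$ with $f_1 = gf_2$. The map
$E_{st} \times \cS_{st} \to \cS_{st}^2$ sending $(g,f)$ to $(gf,f)$ is a
fibration, so $P$ is its homotopy pullback to $\cS_s \times \cS_t$. Hence the
homotopy fiber of $P \to E_{st}$ over $1$ is the homotopy fiber product of
$\cS_s$ and $\cS_t$ over $\cS_{st}$. On the other hand, $E_s \times E_t$ acts
compatibly on $P$ and $E_{st}$, transitively on the latter. So $P \to E_{st}$
is a fiber bundle, and its fiber over $1$ is $\cS_N(R)$ by (a).

(c) The components of $\cS_N(R[T])$ meeting $\cS_N(R)$ consist of the systems
equivalent to a system over $R$. The usual simplicial homotopy rescaling $T$
deforms them onto $\cS_N(R)$.
\end{proof}

\subsection*{Step 3: Standard systems}

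Until Step~8 all bundles are trivial, with coordinates $x_1, x_2, \dots$, so
that systems can be composed. Call a system of rank $r$ \emph{standard} if,
Zariski locally on the base, it is equivalent to a monomial map. Let
$\cF \subset \cS_{\cO^r}$ be the union of the components with standard
vertices. By (M1) and (M2), a standard system $\chi$ over $\FF$ acts on $\cF$
by $f \mapsto \chi f$, and equivalent systems $\chi$ give homotopic maps.

Put $G_m(R) = \GL_m(R[\Delta^\bullet]^{\pf})$. Vorst \cite{vorst} proved that
for $R$ essentially smooth over $\FF$ and $r \geq 3$,
\begin{equation} \label{eq:vorst}
\GL_r(R[T_1,\dots,T_j]) = E_r(R[T_1,\dots,T_j])\GL_r(R).
\end{equation}
This passes to perfect closures. So locally on $R$, a simplex of $G_r$ is a
product $eh$ with $e$ in the elementary group and $h$ diagonal over $R^{\pf}$.
For $\mu$ monomial, $\mu eh \sim \mu h$ by (M2). Hence $G_r$ acts on $\cF$ from
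the right by composition. We embed $G_{r-1}$ in $G_r$ by $g \mapsto g \oplus 1$.

Put $\theta_M = (x_1,\dots,x_{r-1},x_r^M)$.

\begin{lemma} \label{lem:homog}
\begin{enumerate}
\item[(a)] Let $\chi$ be a system of rank $m \geq 2$ over $\FF_p$, homogeneous
for some positive weights. For all sufficiently divisible $b$, there is a power
map $\mu$ with $\mu\chi \sim (x_1^b,\dots,x_m^b)$ over $\FF_p$.
\item[(b)] Let $\chi$ be a standard system over $\FF$. For all sufficiently
divisible $M$, there is a monomial map $\mu$ with $\mu\chi \sim \theta_M$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) We may assume that the entries of $\chi$ are polynomials. By graded prime
avoidance, choose homogeneous $h_1,\dots,h_m$ in turn so that
$(h_1,\dots,h_i,\chi_{i+1},\dots,\chi_m)$ and
$(h_1,\dots,h_i,x_{i+1},\dots,x_m)$ are systems. This joins $\chi$ to
$(x_1,\dots,x_m)$ by a chain of systems in which neighbors differ in one entry.

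Let $h$ and $h'$ be the differing entries at one link. The other entries define
a finite union of closures of $\GG_m$-orbits over $\FF$. On each orbit
$h^{\deg h'}/h'^{\deg h}$ is a nonzero constant, hence a root of unity. So
$h^a = h'^{a'}$ on this curve for some $a,a' > 0$. Replacing $h^{ca}$ by
$h'^{ca'}$ is therefore a move, whatever powers the other entries are raised
to. Now work backwards along the chain from $(x_1^b,\dots,x_m^b)$.

(b) As $\chi$ is equivalent to a monomial map, we can achieve
$\mu\chi \sim (x_1^b,\dots,x_{r-1}^b,x_r^{b'})$ for all sufficiently divisible
$b$ and $b'$. Even permutation matrices lie in the elementary group, so by (M2)
the map raising any one coordinate to the $b$-th power is equivalent to
$\theta_b$. Thus $\mu\chi \sim \theta_M$ with $M = b^{r-1}b'$.
\end{proof}

\subsection*{Step 4: Twisted Dickson invariants}

For $q$ a power of $p$, the product
\[
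\prod_{h_1,\dots,h_m \in \FF_q} (t - h_1x_1 - \dots - h_mx_m)
= t^{q^m} + \sum_{i=0}^{m-1} d_i(x)\,t^{q^i}
\]
is an additive polynomial in $t$, by Moore's determinant formula (see for
instance \cite[\S2]{kedlaya} for $q=p$). By Dickson \cite{dickson}, the $d_i$
generate the ring of invariants of $\GL_m(\FF_q)$. Write $D_q$ for the system
$(d_0,\dots,d_{m-1})$ when $m=r$, and $D'_q$ when $m=r-1$.

By Lang's theorem, any $A \in \GL_r(R)$ has the form $g^{-1}g^{(q)}$ over a
finite \'etale cover. The system $D_{q,A} = D_q \circ g$ is independent of $g$
and is defined over $R$. Define $D'_{q,A}$ likewise. We have
\begin{equation} \label{eq:twist}
D_{q,\,h^{-1}Ah^{(q)}} = D_{q,A} \circ h.
\end{equation}

In this step we fix $q$, identify $A$ with the $q$-linear map
$\varphi(x) = Ax^{(q)}$, and write $D_\varphi$ for $D_{q,A}$. At a geometric
point, the $\varphi$-stable subspaces are the rational subspaces for an
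$\FF_q$-structure. Let $\kappa(x)$ be the dimension of the span of
$x, \varphi x, \varphi^2x, \dots$. The additive polynomial attached to $x$ has
$0$ as a root of multiplicity $q^{r-\kappa(x)}$. Hence
\begin{equation} \label{eq:strata}
\text{the first $i$ entries of $D_\varphi$ vanish at $x$}
\iff \kappa(x) \leq r-i.
\end{equation}

We will show that all polynomial families of such systems are steady. The
first case uses an injective projection of a curve, as in \cite{cn}.

\begin{lemma} \label{lem:companion}
Let $R$ be perfect, and let $V_i$ be the span of the first $i$ basis vectors of
$V = R^r$. Let $\varphi$ be an invertible $q$-linear map over $R[T]^{\pf}$ with
$V_{i+1} = V_1 \oplus \varphi V_i$ for $1 \leq i < r$. Then $D_\varphi$ is
steady.
\end{lemma}
\begin{proof}
At every geometric point, the hypothesis gives
\begin{equation} \label{eq:flag}
\kappa(x) \geq r-i+1 \quad\text{for nonzero $x$ in $V_i$ or in $\varphi V_i$.}
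\end{equation}
Write $D_\varphi = (F,d)$, where $d$ is the last entry. By \eqref{eq:strata},
the zero set $C$ of $F$ is the union of the stable lines. By \eqref{eq:flag},
$x_r$ vanishes on the cone $C$ only along the zero section, so the projection
$C \to V/V_1$ is integral. It is also injective on geometric points, since a
difference of two points of $C$ has $\kappa \leq 2 < r$. Therefore
$\cO(V/V_1)^{\pf} \to \cO(C)^{\pf}$ is surjective.

Let $\xi$ be the linear form with kernel $\varphi V_{r-1}$ in which $x_1$ has
coefficient $1$. On $C$, the function $d - \xi$ lies in the radical of $(x_r)$.
So it is the restriction of some $h(x_2,\dots,x_r)$ in the radical of $(x_r)$.
Write $\xi + h = x_1 + h'(x_2,\dots,x_r)$ and put $a = F(-h',x_2,\dots,x_r)$.
Then $a$ is a system on $V/V_1$, and
\[
D_\varphi \sim (F,\,x_1+h') \sim (a,\,x_1+h') \sim (a,\,x_1).
\]

Let $\bar a$ be the restriction of $a$ to $x_r = 0$. It is the restriction of
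$F$ to $\varphi V_{r-2}$, transported by the isomorphism
$\varphi V_{r-2} \to V_{r-1}/V_1$, which carries $\varphi V_i$ to
$V_{i+1}/V_1$. By \eqref{eq:strata} and \eqref{eq:flag}, the tuples
\[
(\bar a_1,\dots,\bar a_i,x_{i+2},\dots,x_{r-1}) \qquad (0 \leq i \leq r-2)
\]
are systems on $V_{r-1}/V_1$. Neighbors differ in one entry, say $g$ and $g'$.
With one spare entry we can exchange these, leaving the others fixed:
$(g,0) \sim (g,g'-g) \sim (g',g'-g) \sim (g',0)$. Hence
\[
\bar a \sim (\bar a_1,\dots,\bar a_{r-2},0) \sim (x_2,\dots,x_{r-1},0).
\]
Lifting these moves, we may assume that $\bar a$ is independent of $T$.

Now $a(T) - a(0)$ is divisible by a positive power of $x_r$. So if
$y = x_r^{1/p^j}$ with $j$ large, the tuple $\tilde a = a(Tx_1/y)$, obtained by
substituting for $T$, has no denominators and restricts to $\bar a$ on
$x_r=0$. Its zero set is $V_1$, so $y$ lies in the radical of its ideal.
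Consequently
\[
(a(0),x_1) \sim (\tilde a,x_1) \sim (\tilde a,x_1-y)
\sim (a(T),x_1-y) \sim (a(T),x_1). \qedhere
\]
\end{proof}

\begin{lemma} \label{lem:dickson}
Let $R$ be a perfect $\FF$-algebra, let $A \in \GL_r(R)$, and let
$e \in E_r(R)$. Then $D_{q,eA} \sim D_{q,A}$.
\end{lemma}
\begin{proof}
A \emph{pair} $(v,w)$ will mean a nonzero vector and a nonzero covector over
$\FF$ with $w(v)=0$. Put $e(T) = 1 + Tv\otimes w$ and
$\varphi_T = e(T)\varphi$, where $\varphi$ is the universal point of $\GL_r$.
Call a point of $\GL_r$ \emph{safe} for $(v,w)$ if $D_{\varphi_T}$ is steady
over a neighborhood of it. By Lemma~\ref{lem:patch}(a), it suffices to show
that every closed point is safe for every pair.

Call $v$ \emph{cyclic} if it lies in no proper stable subspace, and call $w$
\emph{cyclic} if its kernel contains no stable line. These are open conditions
on $\varphi$, and each of them implies safety. Indeed, in the first case put
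$u=v$. In the second, let $u$ span the line defined by
$w(u) = w(\varphi u) = \dots = w(\varphi^{r-2}u) = 0$. In both cases
$u,\varphi u,\dots,\varphi^{r-1}u$ is a basis, and for $i<r$ we have
$\varphi_T^iu \equiv \varphi^iu$ modulo $u,\dots,\varphi^{i-1}u$. So
Lemma~\ref{lem:companion} applies.

Fix $(v,w)$, and let $\varphi_0$ be a closed point with local ring $\cO$. Call
a second pair $(v',w')$ \emph{useful} at $\varphi_0$ if the image of the map
$\varphi_T \colon \AAA^1_{\cO} \to \GL_r$ consists of points safe for
$(v',w')$. Put $e' = 1 + v'\otimes w'$. For a useful pair,
Lemma~\ref{lem:patch}(a) and \eqref{eq:twist} give
\[
D_{e(T)\varphi} \sim D_{e'e(T)\varphi} = D_{e(T)\varphi e'} \circ e'^{-1}
\]
over $\cO[T]$. So $\varphi_0$ is safe for $(v,w)$ if $\varphi_0e'$ is.

Suppose that at each closed point of an open set $\Omega$, the useful pairs are
Zariski dense among all pairs. We claim that all points of $\Omega$ are safe
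for $(v,w)$. By the last paragraph, the closure of the set of unsafe points of
$\Omega$ is stable under right multiplication by all transvections, hence by
$\SL_r$. It consists of unsafe points. But each coset of $\SL_r$ contains a
point for which $v$ is cyclic, so this closure is empty. We apply the claim
twice.

First let $\Omega$ be the locus $w(\varphi v) \neq 0$, and let
$\varphi_0 \in \Omega$. Every line stable under some $\varphi_T$ lies in the
closed subscheme $\Sigma \subset \PP^{r-1}_{\cO}$ defined by
$x \wedge \varphi x \wedge v = 0$. The closed fiber of $\Sigma$ meets the
hyperplane $H$ given by $w(\varphi_0x)=0$ in a finite set. Indeed, these points
are the eigenlines of the $q$-linear endomorphism of $H$ given by $\varphi_0$
followed by projection along $v$, whose kernel has dimension at most one.

Choose $w'$ nonzero at these points and at $v$. On the projective $\cO$-scheme
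$\Sigma' = \Sigma \cap \{w'=0\}$, neither $w(\varphi x)$ nor $x \wedge v$
vanishes anywhere. So the condition that $x$ be $\varphi_T$-stable determines
$T$ as a regular function on $\Sigma'$. The locus in $\AAA^1_{\cO}$ where $w'$
is not cyclic is the image of this function, and is therefore finite over
$\cO$. Let $T_1,\dots,T_j \in \FF$ be its closed points.

The hyperplanes stable under some $e(T)\varphi_0$ with $T \in \FF$ form a
family of dimension at most $1 < r-1$. For general $w'$, the hyperplane
$\ker w'$ is not among them. Then a general $v' \in \ker w'$ is cyclic for each
$e(T_i)\varphi_0$. Now at every point of $\AAA^1_{\cO}$ either $v'$ or $w'$ is
cyclic, so $(v',w')$ is useful. We conclude that for every pair, the condition
$w(\varphi v) \neq 0$ implies safety.

Next let $\Omega = \GL_r$. A general $v'$ is cyclic for $\varphi_0$, satisfies
$w(\varphi_0v') \neq 0$, and makes $v, v', \varphi_0v'$ independent. Choose
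$w'$ with $w'(v')=0$ and $w'(v) \neq 0$. By the previous case, $\varphi_T$ is
safe for $(v',w')$ away from the section of $\AAA^1_{\cO}$ defined by
\[
w'(\varphi v') + T\,w(\varphi v')\,w'(v) = 0.
\]
The closed point $T_0$ of this section is a nonconstant function of $w'$. Also,
$v'$ is cyclic for $e(T)\varphi_0$ for all but finitely many $T \in \FF$. So
for general $w'$, the vector $v'$ is cyclic along the section, and $(v',w')$ is
useful.
\end{proof}

By \eqref{eq:vorst} and Lemma~\ref{lem:dickson}, $D_{q,A}$ is steady for every
simplex $A$ of $G_r$, and is locally equivalent to $D_{q,\diag(u_1,\dots,u_r)}$
for some units $u_i$. The latter equals
$\chi(u_1x_1^{q-1},\dots,u_rx_r^{q-1})$ for a fixed homogeneous system $\chi$
over $\FF_p$. So Lemma~\ref{lem:homog}(a) gives the following.
\begin{enumerate}
\item[(D)] For each $q$ there is a power map $\mu$ such that
$A \mapsto \mu D_{q,A}$ is a map $G_r \to \cF$. This remains true if $\mu$ is
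followed by another monomial map.
\end{enumerate}

\subsection*{Step 5: Frobenius}

Let $\cF'$ be the colimit of copies of $\cF$ indexed by the positive integers
under divisibility, where the transition from stage $M$ to stage $M'$ is
$\theta_{M'/M}$.

By Dickson's theorem, $D_q = \psi(D'_q,x_r)$ for a weighted homogeneous system
$\psi$ over $\FF_p$. By Lemma~\ref{lem:homog}, for sufficiently divisible $M$
there is a monomial map $\mu$ as in (D) with $\mu\psi \sim \theta_M$. Then
$(D'_{q,A},x_r^M) \sim \mu D_{q,A\oplus1}$ for every simplex $A$ of $G_{r-1}$.
Placing $(D'_{q,A},x_r^M)$ at stage $M$ therefore defines a map
\[
\delta_q \colon G_{r-1} \to \cF',
\]
independent of $M$.

Let $\tau_i$ raise the $i$-th coordinate to the $p$-th power, and put
$\sigma = \tau_1\cdots\tau_{r-1}\tau_r^{1-r}$. Then
$\Phi(f) = \sigma f\sigma^{-1}$ defines automorphisms of $\cF$ and $\cF'$. For
$g, A \in G_{r-1}$ we have
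\[
\Phi(fg) = \Phi(f)g^{(p)}, \qquad \Phi(\delta_q(A)) = \delta_q(A^{(p)}).
\]
We also write $\Phi$ for the automorphism $g \mapsto g^{(p)}$ of any $G_m$.
The exponents in $\sigma$ add up to zero, which is the reason for the next
lemma.

\begin{lemma} \label{lem:frob}
For $i \geq 1$, the automorphism $\Phi$ acts trivially on
$\pi_i(\cF'(R),\delta_q(1))$.
\end{lemma}
\begin{proof}
For classes $z,z'$ in a homotopy group of $\cF(R)$, write $z \approx z'$ if
$\chi z = \chi z'$ for some standard system $\chi$ over $\FF$. By
Lemma~\ref{lem:homog}(b), this means that $z$ and $z'$ become equal in
$\cF'(R)$. The relation is preserved by change of base point, and by
conjugation by the $\tau_j$ and by even permutations. We must show that
$\Phi z \approx z$ for $z$ based at $f_0 = (D'_q,x_r^M)$.

Apply Lemma~\ref{lem:homog}(a) to $D'_q$. We get a power map $\mu$ and a path
$f(T)$ from $\mu f_0$ to $\rho = (x_1^b,\dots,x_r^b)$. The path is defined over
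$\FF_p$, and changes only the first $r-1$ entries, using only the first $r-1$
variables. So $\Phi(f(T)) = f(T^p)$, which is homotopic to $f(T)$ relative to
its ends. Since $\mu$ commutes with $\sigma$, it suffices to treat classes $z$
based at $\rho$.

The $\tau_j$ and the even permutations commute with $\rho$. So the group they
generate acts by conjugation on $\pi_i(\cF(R),\rho)/{\approx}$. In this group,
$\sigma = \prod_{j<r}\tau_j\tau_r^{-1}$ is a product of commutators
$[\tau_j,c]$ with $c$ a $3$-cycle. It thus suffices to show that each $3$-cycle
$c$ acts trivially.

Choose $q'$ such that the prime-to-$p$ part of $b$ divides $q'-1$. Then
$D_{q'} = \psi\rho$ for a homogeneous system $\psi$ over $\FF_p$, and
$\psi c = \psi$. Choose a power map $\mu'$ as in (D) for $q'$, with $\mu'\psi$
standard. We have
\[
\mu'\psi(czc^{-1}) = (\mu'\psi z)c^{-1}.
\]
So it is enough that $\SL_r(\FF_p)$ act trivially from the right on
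$\pi_i(\cF(R),\mu'D_{q'})$. An elementary matrix $e(1)$ acts as the loop
\[
\mu'D_{q'} \circ e(T) = \mu'D_{q',\,e(T^{q'}-T)}
\]
does. By (D), this loop is the image of a loop in the contractible simplicial
set $\AAA^1(\FF[\Delta^\bullet])$, so it is trivial.
\end{proof}

\subsection*{Step 6: The Lang tower}

Put $q_j = p^{j!}$. For $m \geq 2$, let $W_m$ be the colimit of copies of
$G_m$, one for each $q = q_j$, where the transition from $q$ to $q^t$ is
\[
A \mapsto AA^{(q)}\cdots A^{(q^{t-1})}.
\]
This map sends $g^{-1}g^{(q)}$ to $g^{-1}g^{(q^t)}$. The group $G_m$ acts on
$W_m$ from the right, by $A \mapsto g^{-1}Ag^{(q)}$ at level $q$. The same
colimit for $m=1$ is $\Pi = \GG_m \otimes \QQ$. It acts on $W_m$ by scalar
multiplication, commuting with $G_m$. Frobenius $\Phi$ acts compatibly on
$G_m$, $W_m$ and $\Pi$.

The affine quadric $Q_j = \GL_{j-1}\backslash\GL_j$ is $\AAA^1$-equivalent to
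$\AAA^j \setminus 0$. We use the following results over $\FF$, for $j \geq 2$.
\begin{enumerate}
\item[(H1)] For $R$ smooth, $Q_j(R[\Delta^\bullet])$ is the space of maps from
$\Spec R$ to $Q_j$ in $\AAA^1$-homotopy theory \cite{ahw2}. At a local ring $R$,
its homotopy groups are the values of the $\AAA^1$-homotopy sheaves
\cite{morel}, and it is the quotient of $\GL_j(R[\Delta^\bullet])$ by
$\GL_{j-1}(R[\Delta^\bullet])$ \cite{lindel}.
\item[(H2)] $Q_j$ is $\AAA^1$-$(j-2)$-connected. Its pointed self-maps are
classified by their degree in $\mathrm{GW}(\FF) = \ZZ$, which is the induced
endomorphism of $\pi_{j-1}^{\AAA^1}(Q_j)$ \cite{morel}.
\item[(H3)] There is a pointed morphism $\beta \colon Q_j \to \SL_j$ whose
composite with $\SL_j \to Q_j$ has degree $(j-1)!$. This is Suslin's factorial
row theorem \cite{suslin2}, applied to the universal unimodular row.
\item[(H4)] The fundamental class $Q_j \to K(\ZZ(j),2j-1)$ is an isomorphism on
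$\AAA^1$-homotopy sheaves tensored with $\QQ$ \cite{afh}.
\end{enumerate}

\begin{lemma} \label{lem:lang}
The following hold on each stalk.
\begin{enumerate}
\item[(a)] $\prod_{j=1}^m(\Phi-p^j)$ annihilates $\pi_i(G_m)\otimes\QQ$ for
all $i \geq 0$.
\item[(b)] The determinant identifies $\pi_0(W_m)$ with $\Pi$, and the scalar
action of $\Pi$ on $\pi_0(W_m)$ is simply transitive.
\item[(c)] Each component of $W_m$ is a simple space, and any orbit map to it
from the identity component $G_m^\circ$ is a rationalization.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $[d]$ be the endomorphism of the homotopy groups of $Q_j$ induced by a map
of degree $d$. Replacing a self-map $f$ by $x \mapsto f(x)\beta(x)$ shows that
$[d+(j-1)!] = [d] + [(j-1)!]$. So all the $[d]$ lie in a finitely generated
abelian group of endomorphisms. In particular Frobenius, all of whose powers
are of the form $[d]$, satisfies a monic polynomial over $\ZZ$. By (H4) it acts
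as $p^j$ rationally. On $Q_1 = \GG_m$ it acts as $p$.

Passing to perfect closures inverts Frobenius on homotopy groups. By (H1),
$L = \pi_i(G_m)$ is an iterated extension of subquotients of the resulting
groups for $Q_1,\dots,Q_m$. This proves (a), and shows that $\Phi$ is an
automorphism of $L$ which is integral over $\ZZ$.

If $q = p^e$, the transition from $q$ to $q^t$ acts on $L$ as
$1 + \Phi^e + \dots + \Phi^{e(t-1)}$. A torsion element of $L$ generates a
finite $\ZZ[\Phi]$-module. On this module $\Phi^e = 1$ for $e$ sufficiently
divisible, and the transition is then multiplication by $t$. So torsion dies in
the colimit.

By (a), the quotient of $L$ by its torsion is filtered by torsion-free
$\ZZ[1/p]$-modules on which $\Phi = p^j$. There the transitions are the
integers $(q^{tj}-1)/(q^j-1)$, and these invert every prime other than $p$.
Hence the colimit is $L \otimes \QQ$. The orbit map through $1$ induces
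$\Phi^e-1$, which is bijective on $L\otimes\QQ$. This proves (c) for the
component of $1$.

Finally, $\pi_0(G_m)$ is the group of units, and a scalar $u$ multiplies the
determinant by $u^m$. This gives (b). Translation by $\Pi$ gives (c) for the
other components.
\end{proof}

In particular, the components of the stalks of $W_m$ are acyclic modulo every
prime, including $p$.

\subsection*{Step 7: A homotopy fixed point}

For a presheaf of Kan complexes $\cY$, form the presheaf
$\cY^* = \varinjlim_J \prod_{j \geq J}\cY$. Its homotopy groups are computed by
the same formula. The maps $\delta_{q_j}$ combine to a $G_{r-1}$-equivariant
map
\[
\delta \colon W_{r-1} \to \cF'^*.
\]
Multiplying $A$ by a scalar $u$ multiplies the entry $d_i$ of $D'_{q,A}$ by
$u^{(q^{r-1}-q^i)/(q-1)}$. Let $\Pi$ act on $\cF'^*$ by these diagonal
matrices, fixing the last entry. Then $\delta$ is equivariant for
\[
\Lambda = (G_{r-1} \times \Pi) \rtimes \langle\Phi\rangle,
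\]
where $\langle\Phi\rangle$ is infinite cyclic.

\begin{lemma} \label{lem:fixed}
The sheaf $\cF'^*$ has a homotopy fixed point for $G_{r-1}$, such that $\delta$
is equivariantly homotopic to the constant map at that point.
\end{lemma}
\begin{proof}
Write $G = G_{r-1}$, $W = W_{r-1}$ and $\overline W = W/\Pi$. By
Lemma~\ref{lem:lang}, $\overline W$ is connected and
$G^\circ \to \overline W$ is a rationalization. As $\Pi$ is divisible, it
preserves each component of $\cF'^*$ by (M3). So $\delta$ lands in one
component $\cF^\circ$ of the sheaf $\cF'^*$, which is therefore
$\Lambda$-stable. Form the homotopy quotients
\[
\cA = W_{h\Lambda} \longrightarrow \cE = \cF^\circ_{h\Lambda}
\longrightarrow \cB = B\Lambda.
\]
They are connected, and are pointed by the $\Phi$-fixed point $1 \in W$. Thus
$\Phi$ defines an element of each fundamental sheaf. It suffices to extend
$\cA \to \cE$ to a section of $\cE \to \cB$.

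Let $\Gamma = \GG_m/\GG_m^{p-1}$. The determinant on $G$ gives a homomorphism
$\Lambda \to \Gamma$. It identifies $\Gamma$ with the quotient of $\pi_1\cB$ by
the normal closure of $\Phi$. The same is true for $\pi_1\cA$, because
$\cA = \overline W_{h(G\rtimes\langle\Phi\rangle)}$ and $\Phi-1$ is bijective
on $\pi_1\overline W$.

We claim that the map between the $\Gamma$-covers of $\cA$ and $\cB$ is an
integral homology isomorphism on stalks. Let $G^1 = \ker(G \to \Gamma)$. The
covers are the mapping tori of $\Phi$ on
\[
\cA_1 = \overline W_{hG^1}, \qquad \cB_1 = BG^1 \times B\Pi.
\]
Modulo any prime, $\overline W$ and $B\Pi$ are acyclic, so $\cA_1 \to \cB_1$ is
a homology isomorphism. Rationally, it suffices to show that $\Phi-1$ is
bijective on the reduced homology of $\cA_1$ and of $\cB_1$, since both mapping
tori then have the homology of the circle.

Let $Z \subset G^1$ be the group of $(p-1)$-th powers of scalars. The
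homomorphism $G^\circ \times Z \to G^1$ has finite kernel and abelian torsion
cokernel. So it induces a surjection on the rational homology of any homotopy
quotient. Now $Z$ acts trivially on $\overline W$, and
$\overline W_{hG^\circ}$ is rationally acyclic. Hence the rational homology of
$\cA_1$ is a quotient of that of $BZ$, and that of $\cB_1$ is a quotient of
that of $BG^\circ \times BZ \times B\Pi$. By Lemma~\ref{lem:lang}(a) and
induction up the Postnikov towers, these are annihilated in each positive
degree by a polynomial in $\Phi$ whose roots are positive powers of $p$. This
proves the claim.

Let $H$ be the normal closure of $\Phi$ in $\pi_1\cE$. By
Lemma~\ref{lem:frob}, $H$ acts trivially on all homotopy sheaves of
$\cF^\circ$. Let $\cE_1 \to \cE$ be the cover belonging to the subgroup
generated by $H$ and the image of $\pi_1\cA$. The map from $\cA$ lifts to
$\cE_1$. By the description of $\Gamma$ above, $\pi_1\cE_1$ surjects onto
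$\pi_1\cB$, and $\pi_1\cE_1/H = \Gamma$.

So the fiber of $\cE_1 \to \cB$ is a connected cover of $\cF^\circ$, and
$\pi_1\cE_1$ acts on its homotopy sheaves through $\Gamma$. In particular its
fundamental sheaf is abelian. The Postnikov stages of $\cE_1 \to \cB$ are
therefore torsors under sheaves $K(L,i)$, with $L$ a sheaf of $\Gamma$-modules.
By the claim, $H^*(\cB,\cA;L) = 0$ for all such $L$. The section over $\cA$
thus extends uniquely at each stage, and so it extends in the limit.
\end{proof}

\subsection*{Step 8: The top Chern class}

We first pass from $D'_q$ back to $D_q$. For each $i$ and $j$, choose a power
$q_{ij}$ of $q_j$ such that the prime-to-$p$ part of $i!$ divides $q_{ij}-1$.
By Dickson's theorem,
\[
D_{q_{ij}} = \psi_{ij}(D'_{q_j},x_r^{i!})
\]
for a weighted homogeneous system $\psi_{ij}$ over $\FF_p$. Choose a power map
$\mu_{ij}$ as in (D) for $q_{ij}$, with $\mu_{ij}\psi_{ij}$ standard.

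Define $\cF'^* \to \cF^{**}$ by sending an element $f$ at stage $M$ of the
$j$-th factor to the sequence $(\mu_{ij}\psi_{ij}\theta_{i!/M}f)_{i \geq M}$.
Define $W_r \to \cF^{**}$ by $A \mapsto (\mu_{ij}D_{q_{ij},A_{ij}})$, where
$A_{ij}$ is the image of $A$ under the transition to $q_{ij}$. Both maps are
$G_r$-equivariant. They agree on $W_{r-1}$, which maps to $\cF'^*$ by $\delta$
and to $W_r$ by $A \mapsto A \oplus 1$.

Put $Q = G_{r-1}\backslash G_r$ and $W' = W_{r-1} \times^{G_{r-1}} G_r$.
Inducing the fixed point of Lemma~\ref{lem:fixed} up to $G_r$, we obtain a
$G_r$-equivariant map from the pushout of $Q \leftarrow W' \to W_r$ to
$\cF^{**}$.

Now let $Y$ and $N$ be as in Proposition~\ref{prop:bundle}. Twist all of these
sheaves by the frame torsor of $N$, keeping the same names for $Q$, $W'$ and
$W_r$. The twist of $\cF^{**}$ maps to $\cS_N^{**}$, so we have a map of
sheaves over $Y$
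\begin{equation} \label{eq:pushout}
Q \sqcup_{W'} W_r \longrightarrow \cS_N^{**}.
\end{equation}
Properties (b) and (c) of Lemma~\ref{lem:patch} are preserved by products and
filtered colimits, so they hold for $\cS_N^{**}$. In particular, a global
section of this sheaf yields a system on $N$. It remains to find one.

Let $K$ be the sheaf over $Y$ of null-homotopies of $c_r(N)$ in the motivic
Eilenberg--MacLane space $K(\QQ(r),2r)$. Since $c_r(N)$ is torsion, $K$ has a
global section, and so $K \simeq K(\QQ(r),2r-1)$. The universal class $c_r$ is
the restriction of the Thom class, so it has a null-homotopy on $B\GL_{r-1}$,
whose restriction to the fiber $Q_r$ is the fundamental class. The sheaf $K$ is
$\AAA^1$-invariant, and is unchanged by passing to perfect closures because
Frobenius acts as $p^r$. We therefore get a map $Q \to K$. By (H1), (H2) and
(H4), it is on each stalk the rationalization of a simply connected space.

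Put $\Pi_N = \pi_0W' = \pi_0W_r$, which is locally isomorphic to $\Pi$, and put
\[
P = (Q \times \Pi_N) \sqcup_{W'} W_r.
\]
We claim that $Q \times \Pi_N \to P$ is a rationalization on each component of
each stalk. Such a component $P_c$ is a pushout of connected spaces
$Q \leftarrow W'_c \to W_{r,c}$, and the fiber of $W'_c \to Q$ is a component
of $W_{r-1}$. Lemma~\ref{lem:lang}(c) gives the following.
\begin{enumerate}
\item[(i)] Modulo any prime, $W'_c \to Q$ is a homology isomorphism and
$W_{r,c}$ is acyclic. So $P_c$ is acyclic modulo every prime.
\item[(ii)] An orbit map $G_r^\circ \to W'_c$ is a rational homology
isomorphism, because it is one on the fibers over $Q$. So is its composite with
$W'_c \to W_{r,c}$. Hence $Q \to P_c$ is a rational homology isomorphism.
\item[(iii)] The group $\pi_1P_c$ is a quotient of the abelian group
$\pi_1W_{r,c}$. So it equals $H_1(P_c)$, which vanishes by (i) and (ii).
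\end{enumerate}
This proves the claim. As $K$ comes from a complex of sheaves of $\QQ$-vector
spaces, the map $Q \times \Pi_N \to K$ extends over $P$. The resulting map
$P \to K \times \Pi_N$ is an equivalence. Thus the source of
\eqref{eq:pushout} is
\[
Q \sqcup_{Q \times \Pi_N} P \simeq Q \sqcup_{Q \times \Pi_N} (K \times \Pi_N).
\]
This sheaf maps to $K$. Its pullback along a global section $Y \to K$ is the
join $\cT * \Pi_N$, where $\cT = Y \times_K Q$ has connected, rationally
acyclic stalks. So we have a map
\begin{equation} \label{eq:join}
\cT * \Pi_N \longrightarrow \cS_N^{**}.
\end{equation}

\begin{lemma} \label{lem:join}
Over a smooth affine $\FF$-scheme $U$, let $\cY$ be a semi-invariant sheaf, and
let $\cT$ be a pointed sheaf with connected, rationally acyclic stalks. Then
$\cY(U) \to \Map(\cT * \Pi,\cY)$ is an equivalence.
\end{lemma}
\begin{proof}
The join is the suspension of $\cT \wedge \Pi$. Let $\cG$ be the loop sheaf of
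$\cY$ at a point of $\cY(U)$; it is $\AAA^1$-invariant. We must show that the
space of pointed maps from $\cT$ to the sheaf $\Map_*(\Pi,\cG)$ is
contractible. The latter is a sheaf of loop spaces, so it suffices that its
homotopy groups in positive degrees be $\QQ$-vector spaces. Now $\Pi$ is the
colimit of copies of $\GG_m$ along the maps $x \mapsto x^d$. By the Milnor
sequence, it is enough to show that $x \mapsto x^d$ acts as multiplication by
$d$ on
\[
\pi_{i+1}\Map_*(\GG_m,\cG)
= \ker\bigl(\pi_i\cG(\PP^1_U) \to \pi_i\cG(U)\bigr) \qquad (i \geq 0),
\]
and likewise over every $U' \to U$.

The usual argument needs only Zariski descent. A class $\alpha$ in this kernel
vanishes on $\PP^1 \setminus 0$, so it lifts to a class with support at $0$.
The map $x^d$ of $\PP^1$ is $\AAA^1$-homotopic to $h(x) = \prod_{j=1}^d(x-c_j)$
with the $c_j \in \FF$ distinct. By excision, $h^*\alpha$ is a sum of classes
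supported at the $c_j$, each depending only on the germ of $h$ there. The
homotopy $h(c_j+t(x-c_j))/t$ replaces this germ by an affine linear map. Such a
map acts trivially, since $\mathrm{PGL}_2(\FF)$ is generated by unipotent
elements. So each of the $d$ summands equals $\alpha$.
\end{proof}

Lemma~\ref{lem:join} applies locally on $Y$, where $\cT$ has a section and
$\Pi_N \cong \Pi$. By descent, the map
$\cS_N^{**}(Y) \to \Map(\cT * \Pi_N,\cS_N^{**})$ is an equivalence. Its target
is nonempty by \eqref{eq:join}. This proves Proposition~\ref{prop:bundle}, and
with it Theorem~\ref{thm:main}.

\section{Remarks}

The hypothesis of Proposition~\ref{prop:bundle} is necessary. If $Y$ is
connected and $r$ functions cut out the zero section of $N$, then a positive
multiple of the zero section is rationally equivalent to zero. Under the
isomorphism $\CH^r(N) \cong \CH^r(Y)$, this says that $c_r(N)$ is torsion. So
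in rank at least three, the rational top Chern class is the only obstruction.

The proof gives no bound on the degrees of the equations, nor on their
multiplicity along $X$. The assumption $r \geq 3$ enters in several places. The
most serious is Lemma~\ref{lem:companion}, where a union of lines is projected
injectively to a hyperplane; this is impossible in the plane.

In characteristic zero, the relation $\sim$ and the Dickson invariants both
lose the properties we have used. On the other hand, (H4) holds over every
algebraically closed field. Does Proposition~\ref{prop:bundle} hold over the
complex numbers? By Step~1, this would give Corollary~\ref{cor:main} there as
well.

\end{document}
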